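# ITERATIONS WITH NON-TRANSITIVE MEMORY AND THE VALUES OF CICHOŃ'S DIAGRAM

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Over a model of GCH, we determine all assignments of cardinals to Cichoń's diagram with $\mathrm{non}(\mathcal M)<\mathrm{cov}(\mathcal M)$ that can be forced without changing cofinalities. The classical ZFC restrictions are the only ones, and a ccc poset that also forces $\mathfrak a=\mathfrak b$ always suffices. No large cardinals are used.

In particular, all four orders of Cichoń's maximum with $\mathrm{non}(\mathcal M)<\mathrm{cov}(\mathcal M)$ are consistent, each with seven singular values, and so is $\mathrm{cf}(\mathrm{cov}(\mathcal M))<\mathrm{add}(\mathcal M)$.

## 1. INTRODUCTION

**Background.** Mejía [Mej19, Thm. 4.3] forced seven different values in Cichoń's diagram together with $\mathfrak a=\mathfrak b$. Two of these values, $\mathfrak d$ and $\mathrm{non}(\mathcal N)=\mathfrak c$, may be singular. The diagram has since been split into ten values (*Cichoń's maximum*). Goldstern, Kellner and Shelah [GKS19] obtained the order

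$$\aleph_1<\mathrm{add}(\mathcal N)<\mathrm{cov}(\mathcal N)<\mathfrak b<\mathrm{non}(\mathcal M)<\mathrm{cov}(\mathcal M)<\mathfrak d<\mathrm{non}(\mathcal N)<\mathrm{cof}(\mathcal N)<\mathfrak c,$$

and Kellner, Shelah and Tănasie [KST19] exchanged both $\mathrm{cov}(\mathcal N),\mathfrak b$ and $\mathfrak d,\mathrm{non}(\mathcal N)$. The large cardinals in these proofs were removed in [GKMS22a], where only $\mathfrak c$ may be singular. Cardona and Mejía [CM22, Sect. 6] ask about the two orders in which just one pair is exchanged.

With large cardinals, Cichoń's maximum is consistent with two singular values [GKMS22b]. Under large cardinals too, Goldstern, Kellner, Mejía and Shelah have announced five singular values on the right side (see [CM22, Sect. 6]). On the left side, Shelah [Sh00] forced $\mathrm{cf}(\mathrm{cov}(\mathcal N))=\omega$. Cardona, Mejía and Uribe-Zapata [CMU24] combined a singular $\mathrm{cov}(\mathcal N)$ with a separation of the left side. They point out that no FS (finite support) iteration was known to make $\mathrm{non}(\mathcal M)$ singular.

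**Objective 1.** We settle the whole range $\mathrm{non}(\mathcal M)<\mathrm{cov}(\mathcal M)$. An *assignment* is a tuple of cardinals

$$\aleph_1\le\kappa_1\le\kappa_2,\kappa_3\le\kappa_4\le\lambda_4\le\lambda_2,\lambda_3\le\lambda_1\le\lambda_0,$$

with no order prescribed between $\kappa_2,\kappa_3$ or between $\lambda_2,\lambda_3$. A model *realizes* it if

$$\mathrm{add}(\mathcal N)=\kappa_1,\quad \mathrm{cov}(\mathcal N)=\kappa_2,\quad \mathfrak b=\kappa_3,\quad \mathrm{non}(\mathcal M)=\kappa_4,$$
$$\mathrm{cof}(\mathcal N)=\lambda_1,\quad \mathrm{non}(\mathcal N)=\lambda_2,\quad \mathfrak d=\lambda_3,\quad \mathrm{cov}(\mathcal M)=\lambda_4,\quad \mathfrak c=\lambda_0.$$

ZFC imposes the following restrictions on a realized assignment.

- (R1) $\kappa_1$ and $\kappa_3$ are regular.
- (R2) $\mathrm{cf}(\kappa_4),\mathrm{cf}(\lambda_3)\ge\kappa_3$; $\ \mathrm{cf}(\lambda_1),\mathrm{cf}(\lambda_2),\mathrm{cf}(\lambda_4)\ge\kappa_1$; and $\mathrm{cf}(\lambda_0)>\omega$.
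- (R3) If $\kappa_2\le\kappa_3$ then $\mathrm{cf}(\kappa_2)>\omega$.
- (R4) If $\lambda_4=\lambda_3$ then $\mathrm{cf}(\lambda_4)\ge\kappa_4$. If $\lambda_2=\lambda_0$ then $\mathrm{cf}(\lambda_2)\ge\kappa_2$.

Our main result (Theorem 4.2) says that, under GCH, every assignment that satisfies (R1)–(R4) is realized in a ccc extension, provided $\kappa_4<\lambda_4$ or $\kappa_4=\lambda_4$ is regular. Theorem 4.1 replaces GCH by explicit cardinal arithmetic.

**Methods.** We iterate partial Suslin posets, each built from a prescribed set of earlier generic reals, its *memory*. Non-transitive memories, automorphism arguments and fams (finitely additive measures) come from [Sh00]. Limits of sequences of conditions go back to [Mil81] and were developed in [GMS16, KST19, Mej19, BCM21, CMU24]. The finite arguments of Subsection 3.3 take the place of the goodness theory of [JS90].

The difficulty is that a limit must be computable from the memory of its own iterand, and our memories are neither transitive nor linearly ordered. We therefore add many auxiliary Cohen reals, each of which becomes visible to all iterands from some stage on. A free set argument moves everything that a limit depends on into this visible part (Theorem 3.4). A second new ingredient is a game that uses only two copies of each localization condition (Theorem 3.10).

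**Objective 2.** We also force $\mathfrak a=\mathfrak b$, by preserving Hechler's mad family as is done in [BF11, Mej19, BCM21]. Under GCH this recovers the values in [Mej19, Thm. 4.3]. That theorem also forces $\mathrm{MA}_{<\mathrm{add}(\mathcal N)}$, which we do not claim.

**Structure of the paper.** Section 2 defines the iteration, Section 3 proves the preservation theorems, and Section 4 computes the cardinal invariants.

**Some notation.** Lb is Lebesgue measure on $2^\omega$. A *slalom* is a function $\omega\to[\omega]^{<\aleph_0}$. For each $n$, let $\langle C^n_l:l<\omega\rangle$ enumerate the clopen sets of measure $\le2^{-n}$. For $x\in\omega^\omega$ put $N_x:=\bigcap_m\bigcup_{n\ge m}C^n_{x(n)}$; these sets form a base of $\mathcal N$. We use the following relations between $x\in\omega^\omega$ and $y$ (see [BJ95, Thms. 2.3.9, 2.4.1, 2.4.7]).

| relation | unbounding number | dominating number |
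|---|---|---|
| $x\in^*y$, for slaloms $y$ with $\lvert y(i)\rvert\le i$ | $\mathrm{add}(\mathcal N)$ | $\mathrm{cof}(\mathcal N)$ |
| $y\notin N_x$ | $\mathrm{cov}(\mathcal N)$ | $\mathrm{non}(\mathcal N)$ |
| $x\le^*y$ | $\mathfrak b$ | $\mathfrak d$ |
| $x(i)\ne y(i)$ for almost all $i$ | $\mathrm{non}(\mathcal M)$ | $\mathrm{cov}(\mathcal M)$ |

We use the following posets.

- $\mathbb C=\omega^{<\omega}$ is Cohen forcing, $\mathbb D$ is Hechler's dominating forcing, and $\mathbb B$ consists of the closed subsets of $2^\omega$ of positive measure.
- $\mathbb L$ consists of pairs $(n,\varphi)$ with $\varphi$ a slalom and $|\varphi(i)|\le\min\{i,n\}$ for all $i$. An extension increases $n$ and enlarges $\varphi$ without changing $\varphi{\restriction}n$.
- $\mathbb E$ consists of pairs $(s,\varphi)$ with $s\in\omega^{<\omega}$ and $\varphi$ a slalom such that, for some $m$, $|\varphi(i)|\le(i+2)^m$ for all $i$. An extension enlarges $\varphi$ and extends $s$ by values $s'(i)\notin\varphi(i)$. Allowing polynomial width matters in Lemma 3.2.
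- $\mathbb H$ is Hechler's poset for an a.d. family [Hec72]. A condition is a function $h:F\times n\to2$, with a finite set $F$ of *rows* and a *height* $n$. An extension may put at most one $1$ into the rows of $F$ in each new column.

## 2. ITERATIONS WITH NON-TRANSITIVE MEMORY

Throughout Sections 2 and 3, fix an assignment satisfying (R1) and $\mathrm{cf}(\kappa_4)\ge\kappa_3$, and a regular $\delta$ with $\kappa_4\le\delta\le\lambda_4$.

Let
$$\Omega:=(\lambda_1\times\delta\times\beth_\omega(\lambda_0))\cup\{z_i:i<\lambda_1\},\qquad z_i:=(i,\delta,0).$$
Its members are *atoms*. The atom $(i,\rho,\zeta)$ has *block* $i$ and *date* $\rho$. Write $\Omega_\rho$ for the set of atoms of date $\le\rho$, and $\Omega[v]$ for the set of atoms with block in $v$. Let $\Theta$ be the disjoint union of a set $\Theta_c$ of size $\lambda_3$, a set $\Theta_m$ of size $\kappa_3$, and $\Theta_v:=[\lambda_4]^{<\kappa_4}$.

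**Definition 2.1.** A *coordinate* $\alpha$ consists of a type, a level, two labels $a(\alpha)\in[\Omega]^{<\kappa_1}$ and $b(\alpha)\in[\Theta]^{<\kappa_3}$, possibly a *view* $v$, and an index in $\omega_1$. Coordinates that differ only in their index are *twins*.

Type $\mathbb H$ has level $0$, with $a=\emptyset$ and $b=\{\xi\}$ for some $\xi\in\Theta_m$. Type $\mathbb C$ has level $1$, with $a=\{z\}$ and $b=\{\xi\}$ for some $z\in\Omega$ and $\xi\in\Theta_c$. Both types have empty memory. At each level $2\le\rho<\delta$ we have all coordinates of the following forms.

| type | view $v$ | $a$ | $b$ | $A(\alpha)$ | $B(\alpha)$ |
|---|---|---|---|---|---|
| $\mathbb L$ | none | any | any | $\Omega_\rho\cup a$ | $b$ |
| $\mathbb B$ | in $[\lambda_2]^{<\kappa_2}$ | $\emptyset$ | $\{v\cap\lambda_4\}$ | $\Omega_\rho\cup\Omega[v\cup(\lambda_1\smallsetminus\lambda_2)]$ | $\Theta$ |
| $\mathbb D$ | in $\Theta_v$ | $\emptyset$ | any with $v\in b$ | $\Omega_\rho\cup\Omega[v\cup(\lambda_1\smallsetminus\lambda_4)]$ | $b$ |
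| $\mathbb E$ | in $\Theta_v$ | $\emptyset$ | $\{v\}$ | $\Omega_\rho\cup\Omega[v\cup(\lambda_1\smallsetminus\lambda_4)]$ | $\Theta$ |

The *memory* $\mathrm{mem}(\alpha)$ is the set of all $\beta$ of lower level with $a(\beta)\subseteq A(\alpha)$ and $b(\beta)\subseteq B(\alpha)$.

For a set $X$ of coordinates, $a[X]$ and $b[X]$ denote the unions of the respective labels. If $X$ is countable then $|a[X]|<\kappa_1$ and $|b[X]|<\kappa_3$.

**Definition 2.2.** Each coordinate $\alpha$ will add a real $\eta_\alpha$. A *code* is a ground model Borel function applied to a countable sequence of the $\eta_\beta$. These $\beta$ form its *support*. An *$\alpha$-code* is a code with support in $\mathrm{mem}(\alpha)$ whose function takes values in the poset given by the type of $\alpha$.

Let $\mathbb P_1:=\mathbb H$, with the coordinates of level $0$ as rows. For $\rho\ge1$, in $V_\rho:=V^{\mathbb P_\rho}$, let $\mathbb Q_\alpha$ be the set of values of $\alpha$-codes for each $\alpha$ of level $\rho$. Force next with the FS product of these $\mathbb Q_\alpha$. Take direct limits at limit stages, and put $\mathbb P:=\mathbb P_\delta$.

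We regard a condition $p$ as some $h^p\in\mathbb H$ together with $\alpha$-codes $p(\alpha)$ for finitely many $\alpha$ of positive level. Its domain includes the rows of $h^p$. Write $G(\alpha)$ for the generic filter on $\mathbb Q_\alpha$. We say that $p$ *holds at* $\alpha$ if $p(\alpha)\in G(\alpha)$.

**Definition 2.3.** The *pieces* of our posets are:

- for $\mathbb C$, the singletons;
- for $\mathbb L$, the sets given by fixing $n$ and $\varphi{\restriction}n$ and requiring $|\varphi(i)|\le n/2$ for all $i$;
- for $\mathbb B$, the sets $\{x\subseteq[s]:\mathrm{Lb}(x)\ge(1-\varepsilon)\mathrm{Lb}([s])\}$, where the *error* $\varepsilon\in(0,1/4)$ is rational;
- for $\mathbb D$, the sets given by fixing the stem;
- for $\mathbb E$, the sets given by fixing $s$ and $m$.

A condition $p$ is *tame* if the function of each code $p(\alpha)$ takes values in one piece, and the errors at its coordinates of type $\mathbb B$ have sum $<1/4$.

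Any two members of a piece have a common extension. For $\mathbb D$ and $\mathbb E$, so do any finitely many.

**Lemma 2.4.**

(a) *$\mathbb P$ has the ccc, and the tame conditions are dense in each $\mathbb P_\rho$.*

(b) *Every $\mathbb P_\rho$-name of a real is forced to equal a code supported on levels $<\rho$.*

(c) *If $\alpha$ has type $\mathbb L$, $\mathbb B$, $\mathbb D$ or $\mathbb E$, and $x\in\omega^\omega$ has a code supported in $\mathrm{mem}(\alpha)$, then, respectively, $x\in^*\eta_\alpha$, $\ \eta_\alpha\notin N_x$, $\ x\le^*\eta_\alpha$, or $\eta_\alpha$ is eventually different from $x$.*

*Proof.* The usual density and amalgamation arguments for these posets are witnessed by Borel functions, so they work in $\mathbb Q_\alpha$. This gives (c). It also shows that $\mathbb Q_\alpha$ is $\sigma$-linked, so the products are ccc.

For tameness, show by induction on the top level of $p$ that the total error can be made smaller than any $\varepsilon>0$. Extend the lower part to decide pieces for extensions of the top codes, with total error $<\varepsilon/2$. Give these codes a default value in the piece wherever they leave it. Then apply the induction hypothesis with $\varepsilon/2$.

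For (b), let $[x]$ be the closed set of generic objects allowed by the condition $x$. Given $r$ and $x$, one finds in a Borel way $r'\le r$ such that $r'\le x$ or $[r']\cap[x]=\emptyset$. Hence $x\in G(\alpha)$ iff $\eta_\alpha\in[x]$. Similarly, membership of $h^p$ in the generic filter is a Borel statement about its rows. So "$p\in G$" is a Borel statement about countably many $\eta_\beta$, and (b) follows from the ccc. $\square$

Call a permutation $\sigma$ of $\Omega$ *$\rho$-admissible* if it preserves blocks and every $\Omega_{\rho'}$ with $\rho'<\rho$. It acts on coordinates by replacing $a$ with $\sigma[a]$, so it moves only coordinates of types $\mathbb C$ and $\mathbb L$.

**Lemma 2.5.** *A permutation $g$ that sends each coordinate to a twin of itself induces an automorphism of $\mathbb P$. A $\rho$-admissible permutation $g$ induces an automorphism of $\mathbb P_\rho$. In both cases $\eta_\beta$ is sent to $\eta_{g\beta}$, so a code is fixed whenever its support is fixed pointwise.*

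*Proof.* These maps preserve types, levels and the relation $\beta\in\mathrm{mem}(\alpha)$ on the relevant levels. Substitute $g\beta$ for $\beta$ in conditions and codes, and use induction on levels. $\square$

Fix a coordinate $\gamma_{i,\xi}$ of type $\mathbb C$ with labels $\{z_i\}$ and $\{\xi\}$, for each $i<\lambda_1$ and $\xi\in\Theta_c$. Let $c_{i,\xi}$ be its Cohen real.

## 3. PRESERVATION PROPERTIES

### 3.1. Limits.

Here a *fam* is a finitely additive probability measure on $\mathcal P(\omega)$ that vanishes on finite sets. A fam of an inner model can be extended to any outer model.

**Definition 3.1.** A *thread* $t$ is a sequence $\langle\pi^t_k:k<\omega\rangle$ of finitely supported probability measures on pairs $(\alpha,x)$, where $x$ is an $\alpha$-code, together with an *error* $\varepsilon_t>0$. We require the following.

(i) All $\alpha$ occurring in $t$ have the same type and the same positive level.

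(ii) For types $\mathbb B$ and $\mathbb E$, all codes in $t$ take values in one piece. For type $\mathbb B$, this piece has error $\varepsilon_t$.

(iii) Either $t$ is *wandering*, meaning that no $\alpha$ occurs for two different $k$, or $t$ is *rooted*, meaning that only one $\alpha$ occurs and it has type $\mathbb B$ or $\mathbb E$. This $\alpha$ is the *root* of $t$.

Put $X_t(k):=\pi^t_k\{(\alpha,x):x\in G(\alpha)\}$. A family of threads is *coherent* if, for each $k$ and $\alpha$, the $\alpha$-codes occurring at index $k$ in its members take values in one piece, and are all equal when $\alpha$ has type $\mathbb L$.

Let $t$ be rooted of level $\rho$, and let $\Xi$ be a fam of $V_\rho$. In $V_\rho$, a *$\Xi$-limit* of $t$ is a condition $x^*$ of the full poset $\mathbb B$ or $\mathbb E$ with the following property.

- Type $\mathbb B$: for every closed $r\subseteq x^*$,
$$\int\sum_x\pi^t_k(\alpha,x)\,\mathrm{Lb}(r\cap x)\,d\Xi(k)\ge(1-\varepsilon_t)\mathrm{Lb}(r).$$
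- Type $\mathbb E$: $x^*$ has the stem $s$ of the piece and, for every stem $s'$ of an extension of $x^*$,
$$\int\pi^t_k\{(\alpha,(s,\varphi)):s'(i)\notin\varphi(i)\text{ for }|s|\le i<|s'|\}\,d\Xi(k)\ge1-\varepsilon_t.$$

**Lemma 3.2.** *Every rooted thread has a $\Xi$-limit.*

*Proof.* For type $\mathbb B$, the left side defines a finitely additive function of Borel sets $r$, bounded by Lb. It is therefore a measure with a density $f\le1$. The average of $f$ on $[s]$ is at least $1-\varepsilon_t$. Take a closed subset of $\{f\ge1-\varepsilon_t\}$ of positive measure.

For type $\mathbb E$, let $\psi(i)$ be the set of $l$ with
$$\int\pi^t_k\{(\alpha,(s,\varphi)):l\in\varphi(i)\}\,d\Xi\ge\varepsilon_t(i+2)^{-2}.$$
Then $|\psi(i)|\le(i+2)^{m+2}/\varepsilon_t$. Since $\sum_i(i+2)^{-2}<1$, the condition $(s,\psi)$ is a limit. $\square$

**Lemma 3.3.** *Work in $V_\rho$. Let $\Xi$ be a fam and $\mathcal T$ a coherent family of threads of level $\rho$. Suppose that each rooted $t\in\mathcal T$, with root $\alpha$, has a $\Xi$-limit $x^*_t\in\mathbb Q_\alpha$. Then in $V_{\rho+1}$ some fam $\Xi'\supseteq\Xi$ satisfies*

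$$\int X_t\,d\Xi'\ge1-\varepsilon_t\quad\text{whenever $t$ is wandering, or $t$ has root $\alpha$ and }x^*_t\in G(\alpha).\tag{$\star$}$$

*Proof.* Consider finitely many threads $t_j$ as in $(\star)$, positive rationals $c_j$, and a bounded $g:\omega\to\mathbb R$ in $V_\rho$. It suffices to prove
$$\sup_k\Big(g(k)+\sum_jc_jX_{t_j}(k)\Big)\ge\int g\,d\Xi+\sum_jc_j(1-\varepsilon_{t_j}).\tag{1}$$
Indeed, the convex cone generated by the functions $g-\int g\,d\Xi$ and $X_t-(1-\varepsilon_t)$ then misses the open cone of functions with negative supremum. The Hahn–Banach theorem separates these cones by a mean, which gives $\Xi'$.

We prove (1) by density. Let $r$ be a condition of the product at level $\rho$ that lies below the limits of the rooted $t_j$. For all but finitely many $k$, the coordinates occurring at index $k$ in the wandering $t_j$ are outside $\mathrm{dom}\,r$. For such $k$, choose a random extension of $r$ as follows. At each coordinate $\alpha$, consider the finitely many conditions that occur there at index $k$ in the $t_j$.

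- If $\alpha\notin\mathrm{dom}\,r$ is not of type $\mathbb B$, take a common extension of them. Coherence provides one.
- If $\alpha\notin\mathrm{dom}\,r$ has type $\mathbb B$, pick a uniformly random point of the set $[s]$ of their piece. Intersect $[s]$ with those conditions that contain the point.
- At a root of type $\mathbb B$, do the same with $r(\alpha)$ in place of $[s]$.
- At a root of type $\mathbb E$, add to $r(\alpha)$ the slaloms of those conditions that are obeyed by the stem of $r(\alpha)$.

The intersections have positive measure almost surely. Let $P_j(k)$ be the expected $\pi^{t_j}_k$-measure of the pairs $(\alpha,x)$ for which the extension is below $x$ at $\alpha$. By the definitions of pieces and limits, $\int P_j\,d\Xi\ge1-\varepsilon_{t_j}$.

Given $\zeta>0$, there is thus a non-exceptional $k$ at which $g+\sum_jc_jP_j$ exceeds the right side of (1) minus $\zeta$. Some outcome of the random choice is at least as good as the expectation. That outcome forces (1) up to $\zeta$. $\square$

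The limit given by Lemma 3.2 need not belong to $\mathbb Q_\alpha$. The next theorem arranges that it does.

**Theorem 3.4.** *Let $\mathcal T$ be a countable coherent family of threads with finitely many levels and finitely many roots. Let $\dot\Xi_0$ be an $\mathbb H$-name of a fam. Then there are a $\mathbb P$-name $\dot\Xi$ of a fam extending $\dot\Xi_0$, and an $\alpha$-code $x^*_t$ for each $t\in\mathcal T$ with root $\alpha$, such that $\mathbb P$ forces $(\star)$ for $\dot\Xi$ and all $t\in\mathcal T$.*

*Proof.* Fix $\rho^*<\delta$ above all levels of $\mathcal T$. Let $S$ be the union of the labels $a(\beta)$ of all $\beta$ that occur in $\mathcal T$, either as coordinates or in supports of codes. Then $|S|<\kappa_1$. Let $m$ be the number of roots, and put $\mu_j:=\beth_{m+1-j}(\lambda_0)$ for $j\le m$. Thus $\mu_0>\dots>\mu_m$ and $\mu_j^{\kappa_1}=\mu_j$.

Choose pairwise disjoint sets $H_z\subseteq\Omega\smallsetminus S$ of size $\mu_0$, for $z\in S$. The atoms in $H_z$ are to have the block of $z$ and the date $\min\{\mathrm{date}(z),\rho^*\}$. For a root $\alpha$, we have $H_z\subseteq A(\alpha)$ if $z\in A(\alpha)$, and $H_z\cap A(\alpha)=\emptyset$ otherwise.

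For $f\in\prod_zH_z$, let $\sigma_f$ exchange each $z\in S$ with $f(z)$. It is $\rho^*$-admissible and fixes the roots. Put
$$\mathcal T^*:=\Big\{\sigma_ft:t\in\mathcal T,\ f\in\prod_zH_z\Big\}.$$

We treat the levels of $\mathcal T$ in increasing order, starting with $\dot\Xi=\dot\Xi_0$. Along the way we shrink the $H_z$, and with them $\mathcal T^*$. After $j$ roots have been treated, each $H_z$ will be either a singleton or of size $\mu_j$. After level $\rho$ has been treated, we will have a $\mathbb P_{\rho+1}$-name $\dot\Xi$ and codes $x_t^*$ such that $(\star)$ is forced for all members of $\mathcal T^*$ of level $\le\rho$.

Let $\rho$ be the next level. Extend $\dot\Xi$ to a $\mathbb P_\rho$-name of a fam of $V_\rho$.

*Step 1: coherence.* Shrink $H_z$ to a singleton for each $z\in S\cap\Omega_\rho$. This is the only way in which singletons arise. The members of $\mathcal T^*$ of level $\rho$ now form a coherent family. For types $\mathbb B$, $\mathbb D$ and $\mathbb E$, the maps $\sigma_f$ change neither coordinates nor pieces. Suppose that $\sigma_f\alpha=\sigma_{f'}\alpha'$ has type $\mathbb C$ or $\mathbb L$. Since the $H_z$ are disjoint, $\alpha=\alpha'$ and $f,f'$ agree on $a(\alpha)$. They also agree on $S\cap\Omega_\rho$. Hence they act in the same way on the $\alpha$-codes occurring in $\mathcal T$.

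*Step 2: limits.* Treat the roots of level $\rho$ one at a time. Suppose that $j$ roots have been treated and that $\alpha$ is the next. For $z\in S\cap A(\alpha)$, shrink $H_z$ to size $\mu_{j+1}$ unless it is a singleton.

If $t$ has root $\alpha$, then $\sigma_ft$ depends only on $f{\restriction}(S\cap A(\alpha))$. So at most $\mu_{j+1}$ members of $\mathcal T^*$ have root $\alpha$. For each of them choose a code for a $\dot\Xi$-limit, supported on levels $<\rho$. Let $E$ be the set of atoms outside $A(\alpha)$ that occur in the labels of these supports. Then $|E|\le\mu_{j+1}$.

For $z\in S\smallsetminus A(\alpha)$, the date of $z$ is above $\rho$, so $H_z$ still has size $\mu_j$. Shrink it to a set of size $\mu_{j+1}$ disjoint from $E$. Now $E$ is disjoint from every $H_z$.

Let $\tau$ exchange each atom of $E$ with a fresh atom of the same block and of date $\rho$. Here *fresh* means outside all the $H_z$ and outside the labels of the supports of all limit codes chosen so far. The atoms of $E$ have dates above $\rho$, so $\tau$ is $\rho$-admissible. It fixes $\mathbb H$ and all members of $\mathcal T^*$ of level $\le\rho$. Apply $\tau$ to $\dot\Xi$ and to all limit codes chosen so far.

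By Lemma 2.5, everything forced about these objects is still forced. The limit codes of a root $\alpha'$ treated earlier remain $\alpha'$-codes, because $\tau$ either fixes an atom occurring in them or sends it into $\Omega_\rho$ within its block. At a lower level this suffices since $\tau$ preserves $A(\alpha')$, and at level $\rho$ since $\Omega_\rho\subseteq A(\alpha')$. The new limit codes now involve only atoms of $A(\alpha)$. As $B(\alpha)=\Theta$, they are $\alpha$-codes.

*Step 3.* Apply Lemma 3.3 to the members of $\mathcal T^*$ of level $\rho$.

After the last level, pick any $f$ in the remaining product. The conclusion holds in $\mathbb P_{\rho^*}$ for $\sigma_f\mathcal T$. Apply $\sigma_f^{-1}$, and extend the fam to $V_\delta$. $\square$

### 3.2. Preservation of unbounded families and of the mad family.

From now on $\dot y$ is a code with support $X$. Suppose that a tame $p$ is given with a distinguished coordinate $\gamma\in\mathrm{dom}\,p$ of type $\mathbb C$. Put $n:=|p(\gamma)|$, and let $p^l\le p$ be obtained by appending $l$ to $p(\gamma)$. If $p$ forces a statement about $\eta_\gamma(n')$ for almost all $n'$, we extend $p$ so that it forces this statement for $n'=n$.

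**Definition 3.5.** A *frame* is a pair $Z_1\subseteq Z_2$ of sets of coordinates, closed under twins, such that:

- $X\subseteq Z_1$ and $\gamma\notin Z_2$;
- $Z_1$ contains the memories of its members of types $\mathbb L$ and $\mathbb D$;
- $Z_2$ contains the memories of its members of type $\mathbb L$.

Choose distinct twins outside $\mathrm{dom}\,p$: twins $\beta_k$ of each $\beta\in\mathrm{dom}\,p\cap(Z_2\smallsetminus Z_1)$, and twins $\beta_{k,l}$ of each $\beta\in\mathrm{dom}\,p\smallsetminus Z_2$, for $k,l<\omega$. Let $g_{k,l}$ exchange each such $\beta$ with $\beta_k$ or $\beta_{k,l}$, respectively. The *array* consists of the conditions $p_{k,l}:=g_{k,l}\,p^l$. Each $g_{k,l}$ fixes $\dot y$.

For $\beta\in\mathrm{dom}\,p$ of positive level, consider the pair
$$\big(g_{k,l}\beta,\ p_{k,l}(g_{k,l}\beta)\big).\tag{2}$$
If $\beta\in Z_1$ has type $\mathbb C$, $\mathbb L$ or $\mathbb D$, this pair is always $(\beta,p(\beta))$, and we call $\beta$ *constant*. If $\{\beta\}\cup\mathrm{mem}(\beta)\subseteq Z_2$, the pair does not depend on $l$.

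Let $\nu=\langle\nu_k:k<\omega\rangle$ be a sequence of finitely supported probability measures on $\omega$. For non-constant $\beta$, the distributions of (2) under the $\nu_k$ form a thread $t_{\beta,\nu}$. It is rooted if $\beta\in Z_1$ and wandering otherwise. By the observations after (2), all these threads form a coherent family. Assign errors depending only on $\beta$, with sum $<1/4$. For types other than $\mathbb B$ they can be as small as we like.

Apply Theorem 3.4 to countably many sequences $\nu$ for which each root carries only one thread. Let $q$ consist of the limit codes, the codes $p(\beta)$ for constant $\beta$, and the restriction of $h^p$ to the rows in $Z_1$. Then $q$ forces, for each of these $\nu$,
$$\int\nu_k\{l:p_{k,l}\text{ holds at all its coordinates of positive level}\}\,d\dot\Xi(k)\ge3/4.\tag{3}$$
If $Z_1$ contains all coordinates of level $0$, then the event in (3) is just $p_{k,l}\in\dot G$.

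**Theorem 3.6.** *Let $\dot y$ be a code for a member of $\omega^\omega$.*

(a) *If $\xi\notin b[X]$, then $\Vdash c_{i,\xi}\not\le^*\dot y$.*

(b) *Put $w:=b[X]\cap\Theta_v$. If $i\in\lambda_4\smallsetminus\bigcup w$ and $z_i\notin a[X]$, then $\Vdash\exists^\infty n\ (c_{i,\xi}(n)=\dot y(n))$.*

*Proof.* Let $\gamma:=\gamma_{i,\xi}$.

(a) Otherwise, take a tame $p$ forcing $\eta_\gamma(n)\le\dot y(n)$. Use the frame $Z_1=Z_2=\{\beta:\xi\notin b(\beta)\}$, and let $\nu_k$ be concentrated at $k$. By (3), $q$ forces $p_{k,k}\in\dot G$ for infinitely many $k$. But $p_{k,k}$ forces $k\le\dot y(n)$, a contradiction.

(b) Otherwise, take a tame $p$ forcing $\eta_\gamma(n)\ne\dot y(n)$. Put
$$Z_2:=\{\beta:z_i\notin a(\beta)\},\qquad Z_1:=\{\beta\in Z_2:b(\beta)\cap\Theta_v\subseteq w\}.$$
If $\alpha\in Z_1$ has a view $v$, then $v\cap\lambda_4\in w$, so $z_i\notin A(\alpha)$. Hence all members of $Z_1$ have their memory in $Z_2$. It follows that $(Z_1,Z_2)$ is a frame, and that its rooted threads do not depend on $\nu$.

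For each $l$, take the sequence $\nu$ that is constantly concentrated at $l$. By (3), $q$ forces that for every $l$ there is a $k$ with $p_{k,l}\in\dot G$. Since $p_{k,l}$ forces $\dot y(n)\ne l$, this is a contradiction. $\square$

**Theorem 3.7.** *$\mathbb P$ forces that the a.d. family added by $\mathbb H$ is maximal.*

*Proof.* Let $\dot y$ be a code for an infinite subset of $\omega$. Choose $\xi\in\Theta_m\smallsetminus b[X]$ and a row $\alpha$ with $b(\alpha)=\{\xi\}$. It suffices to rule out a tame $p$ forcing both that $\dot y\cap\eta_\alpha\subseteq n$ and that $\dot y$ is not almost covered by finitely many members of the family. We may assume that $\alpha$ is a row of $h^p$ and that $n$ is the height of $h^p$.

Form the array for $Z_1=Z_2=\{\beta:\xi\notin b(\beta)\}$, with no distinguished $\gamma$ and with $l=0$ throughout. Write it as $p_k=g_kp$. Let $F$ be the set of rows of $h^p$ in $Z_1$, and let $h:=h^p{\restriction}(F\times n)$. Let $\dot K$ be an $\mathbb H$-name for the set of $k$ such that $g_kh^p$ is in the generic filter and
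$$[n,k)\subseteq\eta_{g_k\alpha}\cup\bigcup_{\beta\in F}\eta_\beta.$$

Then $h$ forces that $\dot K$ is infinite. To see this, let $h'\le h$. Take $k$ above the height of $h'$ such that the rows of $g_kh^p$ outside $F$ are not rows of $h'$. Extend $h'$ by zeros to height $k$, and add these rows, copying $g_kh^p$ below $n$. On $[n,k)$, put a $1$ in row $g_k\alpha$ exactly when no row of $F$ has one, and put zeros in the other new rows. The result extends both $h'$ and $g_kh^p$, and forces $k\in\dot K$.

Choose $\dot\Xi_0$ so that $h$ forces $\dot\Xi_0(\dot K)=1$. By (3), $q$ forces $p_k\in\dot G$ for infinitely many $k\in\dot K$. For each such $k$ we have $\dot y\cap[n,k)\subseteq\bigcup_{\beta\in F}\eta_\beta$. Hence $\dot y$ is almost covered by $\bigcup_{\beta\in F}\eta_\beta$, contrary to what $p_k$ forces. $\square$

### 3.3. Preservation of the witnesses for measure.

**Lemma 3.8.** *Let $p_u$ $(u\in U)$ be finitely many conditions with the same $\mathbb H$-part. Let $\alpha_1,\dots,\alpha_L$ be distinct coordinates of type $\mathbb B$, listed by non-decreasing level. Assume that the codes $p_u(\alpha_j)$ take values in one piece, of error $\varepsilon_j$. Assume also that at every other coordinate the conditions $p_u(\alpha)$ are forced to have a common extension.*

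*Consider the following game. In round $j$, we choose a probability measure on $U_j:=\{u:\alpha_j\in\mathrm{dom}\,p_u\}$, and the opponent removes a set $K_j\subseteq U_j$ of measure $\le\varepsilon_j$. For each of our strategies, there are a play following it and a condition below all $p_u$ with $u\notin\bigcup_jK_j$.*

*Proof.* Build the condition level by level, taking common extensions at the other coordinates. At $\alpha_j$, work in the extension by the lower levels. A uniformly random point of the set $[s]$ of the piece misses each $p_u(\alpha_j)$ with probability $\le\varepsilon_j$. So the expected measure of the set of $u$ that it misses is $\le\varepsilon_j$. Hence there is a set $K_j$ of measure $\le\varepsilon_j$ such that $\bigcap_{u\in U_j\smallsetminus K_j}p_u(\alpha_j)$ has positive Lebesgue measure. Extend the lower part to decide $K_j$, and put this intersection at $\alpha_j$. $\square$

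Let $Y$ be a finite set and $0<\theta<1$. For $T\subseteq Y$, let $\Pr_T$ be the distribution of a random set $J\subseteq Y$ that contains $T$ and contains each other point independently with probability $\theta$.

**Lemma 3.9.** *Let $K\subseteq\mathcal P(Y)$, $\varepsilon>0$, $\Pr_T(K)\le\varepsilon$ and $s\ge1$. Then there is $C\subseteq Y\smallsetminus T$ of size $\le s/(\varepsilon^2\theta^s)$ such that $\Pr_{T\cup T'}(K)\le2\varepsilon$ whenever $|T'|\le s$ and $T'\cap C=\emptyset$.*

*Proof.* Take a maximal pairwise disjoint family of sets $T_1,\dots,T_M\subseteq Y\smallsetminus T$ of size $\le s$ with $\Pr_{T\cup T_j}(K)>2\varepsilon$. Let $C$ be its union. Under $\Pr_T$, the events $J\supseteq T_j$ are independent and have probabilities $\theta_j\ge\theta^s$. Their centered and normalized indicators are orthonormal, and the $j$-th has inner product at least $\varepsilon\sqrt{\theta_j}$ with $1_K$. Bessel's inequality gives $M\varepsilon^2\theta^s\le1$. $\square$

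Below we take $\theta:=2^{-n-2}$ and $Y=2^N$, and identify $J\subseteq Y$ with a clopen set. Call $J$ *small* if its measure is $\le2^{-n}$. Choose $l(J)$ with $C^n_{l(J)}=J$ when $J$ is small, and put $l(J):=0$ otherwise. By Markov's inequality,
$$\Pr\nolimits_T(J\text{ is not small})\le\tfrac14+2^{n-N}|T|.\tag{4}$$

**Theorem 3.10.** *Assume $z_i\notin a[X]$.*

(a) *If $\dot y$ is a code for a slalom with $|\dot y(n)|\le n$ for all $n$, then $\Vdash\neg(c_{i,\xi}\in^*\dot y)$.*

(b) *If $\dot y$ is a code for a member of $2^\omega$, $i<\lambda_2$, and $i$ is in the view of no member of $X$ of type $\mathbb B$, then $\Vdash\dot y\in N_{c_{i,\xi}}$.*

*Proof.* Let $\gamma:=\gamma_{i,\xi}$.

(a) Otherwise, take a tame $p$ forcing $\eta_\gamma(n)\in\dot y(n)$. For $l<2n+2$, obtain $p_l$ from $p^l$ by exchanging the $\beta\in\mathrm{dom}\,p$ with $z_i\in a(\beta)$ with new twins, different for different $l$. The codes at the remaining coordinates of types $\mathbb C$ and $\mathbb L$ do not change. Apply Lemma 3.8 to all coordinates of type $\mathbb B$, always playing the uniform measure. We get a condition below at least three quarters of the $p_l$. It forces $|\dot y(n)|>n$, a contradiction.

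(b) Otherwise, take a tame $p$ forcing $\dot y\notin C^n_{\eta_\gamma(n)}$. The number $N$ will be chosen later. For $e\in\{0,1\}$ and $J\subseteq Y$, obtain $p_{e,J}$ from $p^{l(J)}$ by the following exchanges with distinct twins outside $X\cup\mathrm{dom}\,p$:

- each $\beta\in\mathrm{dom}\,p$ with $z_i\in a(\beta)$ is exchanged with a twin $\beta_{e,J}$;
- each $\beta\in\mathrm{dom}\,p\smallsetminus X$ of type $\mathbb B$ is exchanged with a twin $\beta_e$.

These exchanges fix $\dot y$. So $p_{e,J}$ forces $\dot y\notin J$ when $J$ is small.

An unmoved coordinate of type $\mathbb L$ or $\mathbb B$ has no $\beta$ with $z_i\in a(\beta)$ in its memory. Its code therefore depends only on $e$. The two resulting conditions lie in one piece, so they have a common extension. Thus Lemma 3.8 applies, with the coordinates $\beta_e$ as $\alpha_1,\dots,\alpha_L$. Round $j$ concerns one value $e(j)$ of $e$, and we regard $K_j$ as a set of $J$'s.

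Define $s_L:=1$ and $s_{j-1}:=s_j+\lceil s_j/(\varepsilon_j^2\theta^{s_j})\rceil$. These numbers do not depend on $N$. Choose $N$ with $2^{n-N}s_0<1/4$.

Our strategy maintains disjoint sets $T^0,T^1\subseteq Y$, initially empty. In round $j$, let $T_j$ be the current $T^{e(j)}$, and play $\Pr_{T_j}$. Apply Lemma 3.9 to the reply $K_j$ with $s=s_j$. Add the resulting set $C_j$ to the *other* set $T^{1-e(j)}$. The two sets stay disjoint because $C_j\cap T_j=\emptyset$.

Consider the final $T^0,T^1$ and any $u\in Y$. Choose $e$ with $u\notin T^{1-e}$, and put $T:=T^e\cup\{u\}$. If $e(j)=e$, then $T\smallsetminus T_j$ has size $\le s_j$ and is disjoint from $C_j\subseteq T^{1-e}$. Hence $\Pr_T(K_j)\le2\varepsilon_j$. These bounds have sum $<1/2$. Also $|T|\le s_0$, so by (4) the probability that $J$ is not small is $<1/2$. Thus some small $J\ni u$ is such that $(e,J)$ was never removed.

The condition given by Lemma 3.8 therefore forces $\dot y{\restriction}N\ne u$ for every $u\in Y$, a contradiction. $\square$

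The next theorem is needed only when $\mathrm{cf}(\kappa_2)=\omega$. The idea of passing to the first stage at which a bad real appears, and finding too many such reals there, is Shelah's [Sh00, Lemma 2.7]; see also [CMU24].

**Theorem 3.11.** *Let $\Theta'\subseteq\Theta_c$ have size $\kappa_3$. Then $\mathbb P$ forces that the sets $N_{c_{i,\xi}}$, for $i<\kappa_2$ and $\xi\in\Theta'$, cover $2^\omega$.*

*Proof.* Otherwise there are $\rho_0<\delta$, a code $\dot y$ supported on levels $<\rho_0$, and $p_0\in\mathbb P_{\rho_0}$ forcing that $\dot y$ avoids all these sets and lies in no $V_\rho$ with $\rho<\rho_0$. By Theorem 3.10(b), $\rho_0>2$.

*Choice of $i$.* Suppose first that $\rho_0=\rho+1$. For a finite set $F$ of coordinates of level $\rho$, put $W_F:=V_\rho[\eta_\alpha:\alpha\in F]$. If an extension of $p_0$ forces $\dot y\in W_F$ for some such $F\subseteq X$, pass to that extension and change the code so that $X$ has only finitely many members of level $\rho$. Then choose $i<\kappa_2$ outside the views of those members that have type $\mathbb B$. If there is no such extension, or if $\rho_0$ is a limit, let $i:=0$.

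Choose $\xi\in\Theta'\smallsetminus b[X]$ and put $\gamma:=\gamma_{i,\xi}$. Take a tame $p\le p_0$ in $\mathbb P_{\rho_0}$ that forces $\dot y\notin C^n_{\eta_\gamma(n)}$. Form the array for the frame
$$Z_1:=\{\beta:\xi\notin b(\beta)\},\qquad Z_2:=\{\beta:\xi\notin b(\beta)\text{ or }z_i\notin a(\beta)\}.$$
Let $\nu_k$ be the distribution of $l(J)$ under $\Pr_\emptyset$ for $Y=2^k$. Fix $M>16/\theta^2$. We now define names $\dot y_j$ for $j<M$.

*Successor case.* Among the members of $X\cap\mathrm{dom}\,p$ of level $\rho$, let $F$ consist of those of type $\mathbb B$ with $i$ in their view, and let $U$ consist of the others. By the choice of $i$, the condition $p$ forces $\dot y\notin W_F$. Give the members of $U$ of type $\mathbb E$ errors with sum $\zeta<\theta/4$.

For $j<M$, let $\sigma_j$ exchange the members of $X\smallsetminus F$ of level $\rho$ with new twins, different for different $j$. Put $\dot y_j:=\sigma_j\dot y$. The condition $\sigma_jp_{k,l}$ differs from $p_{k,l}$ only in that the code at each $\beta\in U$ is placed at $\sigma_j\beta$. It forces $\dot y_j\notin C^n_l$ and $\dot y_j\notin W_F$. The $\dot y_j$ lie in mutually generic extensions of $W_F$, so they are pairwise distinct if none of them lies in $W_F$.

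Apply Theorem 3.4 to the threads $t_{\beta,\nu}$ with $\beta\notin U$ and the threads $\sigma_jt_{\beta,\nu}$ with $\beta\in U$ and $j<M$. Let $q$ consist of $h^p$, the limits, and the constant codes of all the $\sigma_jp_{k,l}$.

*Limit case.* Choose $\rho<\rho_0$ with $p\in\mathbb P_\rho$. In $V_\rho$, let $\dot T$ be the tree of all finite sequences that some condition of the quotient forces to be initial segments of $\dot y$. Each $p_{k,l}$ forces that $\dot T$ has infinitely many branches, none of which lies in $C^n_l$. Let the $\dot y_j$ name distinct branches of $\dot T$ whenever it has infinitely many. Put $U:=\emptyset$, $\zeta:=0$ and $\sigma_j:=\mathrm{id}$, and let $q$ be as in (3).

*The contradiction.* Work in an extension with $q\in G$. For an event $\mathcal A$ about pairs $(k,J)$, put $P(\mathcal A):=\int\Pr_\emptyset\{J:(k,J)\in\mathcal A\}\,d\Xi(k)$. Consider the following events.

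- $\mathcal A$: $J$ is small, and $p_{k,l(J)}$ holds at all its coordinates of positive level outside $U$.
- $\mathcal B_j$: $\sigma_jp_{k,l(J)}$ holds at $\sigma_j\beta$ for all $\beta\in U$ of type $\mathbb B$.

The members of $U$ of type $\mathbb B$ have their memory in $Z_2$. So $\mathcal B_j$ depends only on $k$. By $(\star)$ and (4), $P(\mathcal A\cap\mathcal B_j)\ge1/2$. Outside an event of $P$-measure $\le\zeta$, the event $\mathcal A\cap\mathcal B_j$ implies $\sigma_jp_{k,l(J)}\in G$. Consequently the $y_j$ are pairwise distinct, and
$$P(\mathcal A\cap\mathcal B_j\cap\{y_j\in J\})\le\zeta.$$

For large $k$, the events $y_j\in J$ are independent, each with probability $\theta$. For each such $k$, the function
$$\Phi:=\frac1M\sum_{j<M}1_{\mathcal B_j}\big(1_{y_j\in J}-\theta\big)$$
therefore has second moment $\le1/M$. Integrating $1_{\mathcal A}\Phi$ gives
$$\zeta\ge\frac1M\sum_{j<M}P(\mathcal A\cap\mathcal B_j\cap\{y_j\in J\})\ge\frac\theta2-\frac1{\sqrt M}>\frac\theta4,$$
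a contradiction. $\square$

## 4. APPLICATIONS

**Theorem 4.1.** *Consider an assignment that satisfies (R1), (R3) and $\mathrm{cf}(\kappa_4)\ge\kappa_3$. Assume that some regular $\delta$ lies in $[\kappa_4,\lambda_4]$, and that*
$$\lambda_i^{<\kappa_1}=\lambda_i\ \ (i=1,2,4),\qquad\lambda_4^{<\kappa_4}\le\lambda_3=\lambda_3^{<\kappa_3},\qquad\lambda_2^{<\kappa_2}\le\lambda_0=\lambda_0^{\aleph_0}.$$
*Then some ccc poset forces that the assignment is realized and that $\mathfrak a=\mathfrak b$.*

*Proof.* We first show that $\mathbb P$ forces all the values except that of $\mathfrak c$. Note that $|\Theta|=\lambda_3$.

*Lower bounds on the left and upper bounds on the right.* Let $X$ be the union of the supports of $\mu<\kappa_i$ codes, where $i\in\{1,2,3,4\}$. Then $|a[X]|<\kappa_i$, and $|b[X]|<\kappa_3$ if $\mu<\kappa_3$. Choose $2\le\rho<\delta$ above all levels in $X$ and above all dates $<\delta$ in $a[X]$. Let $v$ be the set of blocks of the atoms in $a[X]$. Then $X$ is contained in the memory of each coordinate of level $\rho$ with the following description.

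- For $i=1$: type $\mathbb L$, with labels $a[X]\cap\{z_j:j<\lambda_1\}$ and $b[X]$.
- For $i=2$: type $\mathbb B$, with view $v\cap\lambda_2$.
- For $i=3$: type $\mathbb D$, with view $v\cap\lambda_4$ and label $b[X]\cup\{v\cap\lambda_4\}$.
- For $i=4$: type $\mathbb E$, with view $v\cap\lambda_4$.

By Lemma 2.4(c), $\mathrm{add}(\mathcal N)\ge\kappa_1$, $\mathrm{cov}(\mathcal N)\ge\kappa_2$, $\mathfrak b\ge\kappa_3$ and $\mathrm{non}(\mathcal M)\ge\kappa_4$.

For a single code, $|v|<\kappa_1$. The numbers of coordinates needed to handle all single codes are therefore at most
$$\delta\cdot\lambda_1^{<\kappa_1}\cdot\lambda_3^{<\kappa_3},\qquad\delta\cdot\lambda_2^{<\kappa_1},\qquad\delta\cdot\lambda_3^{<\kappa_3},\qquad\delta\cdot\lambda_4^{<\kappa_1},$$
respectively. Hence $\mathrm{cof}(\mathcal N)\le\lambda_1$, $\mathrm{non}(\mathcal N)\le\lambda_2$, $\mathfrak d\le\lambda_3$ and $\mathrm{cov}(\mathcal M)\le\lambda_4$.

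*The opposite inequalities.* Fix $\xi_0\in\Theta_c$. By Theorems 3.6 and 3.10, every real $y$ of the appropriate kind satisfies:

- $c_{i,\xi_0}\in^*y$ for fewer than $\kappa_1$ many $i<\lambda_1$;
- $y\notin N_{c_{i,\xi_0}}$ for at most $\kappa_2$ many $i<\lambda_2$, and for fewer than $\kappa_2$ many if $\mathrm{cf}(\kappa_2)>\omega$;
- $c_{0,\xi}\le^*y$ for fewer than $\kappa_3$ many $\xi\in\Theta_c$;
- $y$ is eventually different from $c_{i,\xi_0}$ for fewer than $\kappa_4$ many $i<\lambda_4$.

The last item uses $|w|<\kappa_3\le\mathrm{cf}(\kappa_4)$. For each $i$, either $\kappa_i<\lambda_i$ or both equal the regular cardinal $\delta$. So the four items give all the opposite inequalities, except for $\mathrm{cov}(\mathcal N)\le\kappa_2$ when $\mathrm{cf}(\kappa_2)=\omega$. In that case $\kappa_3<\kappa_2$ by (R3), and Theorem 3.11 gives this inequality.

The mad family of Theorem 3.7 has size $\kappa_3$. Since $\mathfrak b\le\mathfrak a$, we get $\mathfrak a=\kappa_3$.

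*The continuum.* Let $I$ consist of:

- all coordinates of types $\mathbb H$, $\mathbb B$, $\mathbb D$ and $\mathbb E$;
- all coordinates of types $\mathbb C$ and $\mathbb L$ with $a\subseteq\{z_j:j<\lambda_1\}$;
- $\lambda_0$ further coordinates of type $\mathbb C$.

The hypotheses give $|I|=\lambda_0$. Let $\mathbb P'$ be the complete subalgebra of the completion of $\mathbb P$ generated by the reals $\eta_\alpha$ with $\alpha\in I$. It has the ccc and size $\le\lambda_0^{\aleph_0}=\lambda_0$, so it forces $\mathfrak c=\lambda_0$.

Every witness used above consists of reals $\eta_\alpha$ with $\alpha\in I$. The properties we proved assert Borel relations between these witnesses and every real, or every family of fewer than $\kappa_i$ reals. They therefore pass down to $V^{\mathbb P'}$, which has the same cardinals. Thus $\mathbb P'$ is as required. $\square$

**Theorem 4.2.** *Assume GCH. Consider an assignment in which $\kappa_4<\lambda_4$, or $\kappa_4=\lambda_4$ is regular. The following are equivalent.*

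(a) *The assignment is realized in some cofinality-preserving forcing extension.*

(b) *It satisfies (R1)–(R4).*

(c) *Some ccc poset forces that it is realized and that $\mathfrak a=\mathfrak b$.*

*Proof.* It is clear that (c) implies (a).

Assume (b). Under GCH, if $\kappa\le\lambda$ then $\lambda^{<\kappa}\le\lambda^+$, and $\lambda^{<\kappa}=\lambda$ when $\mathrm{cf}(\lambda)\ge\kappa$. So (R2) and (R4) give the cardinal arithmetic of Theorem 4.1. Take $\delta:=\kappa_4$ if $\kappa_4$ is regular, and $\delta:=\kappa_4^+$ otherwise. This proves (c).

Assume (a), and work in the extension. There $\mathrm{add}(\mathcal M)=\kappa_3$ and $\mathrm{cof}(\mathcal M)=\lambda_3$. Conditions (R1) and (R2) follow from König's theorem, the following standard facts, and the theorem of Bartoszyński and Judah that $\mathrm{cf}(\mathrm{cov}(\mathcal M))\ge\mathrm{add}(\mathcal N)$ [BJ95, Thm. 5.1.5]:

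- $\mathfrak b$ is regular and $\mathrm{cf}(\mathfrak d)\ge\mathfrak b$;
- for $\mathcal I\in\{\mathcal M,\mathcal N\}$, $\mathrm{add}(\mathcal I)$ is regular and is at most the cofinalities of $\mathrm{non}(\mathcal I)$ and $\mathrm{cof}(\mathcal I)$.

Condition (R3) is Bartoszyński's theorem that $\mathrm{cov}(\mathcal N)\le\mathfrak b$ implies $\mathrm{cf}(\mathrm{cov}(\mathcal N))>\omega$ [BJ95, Thm. 5.1.17].

The first part of (R4) is an observation of Fremlin. Suppose $\mathrm{cov}(\mathcal M)=\mathrm{cof}(\mathcal M)=\lambda$, and enumerate a base of $\mathcal M$ in order type $\lambda$. For cofinally many initial segments, choose a point outside the union of that segment. This gives a non-meager set of size $\le\mathrm{cf}(\lambda)$. For the second part, if $\mathrm{non}(\mathcal N)=\mathfrak c$, then $2^\omega$ is a union of $\mathrm{cf}(\mathfrak c)$ sets of size $<\mathfrak c$, all of which are null. $\square$

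**Corollary 4.3.** *Each of the following is consistent relative to ZFC.*

(a) *Cichoń's maximum in any of the four orders with $\mathrm{non}(\mathcal M)<\mathrm{cov}(\mathcal M)$, together with $\mathfrak a=\mathfrak b$, where all of $\mathrm{cov}(\mathcal N)$, $\mathrm{non}(\mathcal M)$, $\mathrm{cov}(\mathcal M)$, $\mathfrak d$, $\mathrm{non}(\mathcal N)$, $\mathrm{cof}(\mathcal N)$ and $\mathfrak c$ are singular.*

(b) *$\mathrm{add}(\mathcal M)=\aleph_2$ and $\mathrm{cov}(\mathcal M)=\aleph_{\omega_1}$. In particular, $\mathrm{cf}(\mathrm{cov}(\mathcal M))<\mathrm{add}(\mathcal M)$.*

*Proof.* Start with GCH and apply Theorem 4.2.

For (a), let $\kappa_1=\aleph_2$ and $\kappa_2=\aleph_{\omega_1}$. Let $\kappa_3$ be $\aleph_3$ or $\aleph_{\omega_1+1}$, according to the order wanted on the left. Give the remaining six cardinals the values $\aleph_{\kappa_3\cdot j}$ for $1\le j\le6$ (ordinal products), in the order wanted.

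For (b), let $\kappa_1=\kappa_2=\aleph_1$, $\kappa_3=\kappa_4=\aleph_2$ and $\lambda_4=\aleph_{\omega_1}$. Let the other cardinals be $\aleph_{\omega_1+1}$. $\square$

Seven singular values is optimal, since the other three values $\aleph_1$, $\mathrm{add}(\mathcal N)$ and $\mathfrak b$ are regular. As far as we know, (b) is the first example showing that $\mathrm{add}(\mathcal N)$ cannot be replaced by $\mathrm{add}(\mathcal M)$ in the theorem of Bartoszyński and Judah.

**Remark 4.4.** Our iteration adds Cohen reals cofinally often, so it forces $\mathrm{non}(\mathcal M)\le\delta\le\mathrm{cov}(\mathcal M)$ with $\delta$ regular. It gives no information when $\mathrm{cov}(\mathcal M)<\mathrm{non}(\mathcal M)$, or when these two cardinals have the same singular value.
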